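\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\bl}{\mathsf b}
\newcommand{\wh}{\mathsf w}
\newcommand{\f}{\mathsf f}
\newcommand{\e}{\mathsf e}
\newcommand{\x}{\mathsf x}
\newcommand{\K}{\mathsf K}
\newcommand{\A}{\mathsf A}
\newcommand{\G}{\mathsf G}
\newcommand{\ang}{\mathcal A}
\newcommand{\dom}{\mathcal D}
\newcommand{\liq}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\dab}{\mathbf d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\res}{res}
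\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Dimer models with connections on astroidal zig-zag graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Berggren, Borodin and George inverted Fock's Kasteleyn matrix on astroidal zig-zag (AZ) graphs by a double contour integral on the spectral curve. We extend their formula to Kasteleyn matrices twisted by an arbitrary $\mathrm{GL}_d$-connection, that is, to arbitrary invertible matrix edge weights. Their scalar kernel is replaced by the Szeg\H{o} kernel of a vector bundle of rank $d+\sum_\f\rank(\rho_\f-1)$, where $\rho_\f$ is the monodromy around the face $\f$.

For periodic angles and finitely many monodromies in the rough region satisfying $(\rho_\f-1)^2=0$, we compute the scaling limits of the twisted inverse and determinant.

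As a consequence, we prove the Kenyon--Okounkov prediction for AZ graphs, for every Newton polygon and every genus. In the rough region, the height fluctuations are asymptotically a Gaussian free field plus an independent harmonic function with discrete Gaussian boundary values.
\end{abstract}

\tableofcontents

\section{Introduction}

Edge correlations of the dimer model on a planar bipartite graph are minors of the inverse Kasteleyn matrix \cite{Ken97}, but this inverse can rarely be computed. Berggren--Borodin--George \cite{BBG} found a class of finite subgraphs $\G_\beta$ of any minimal periodic graph $\G$ for which it can, the \emph{astroidal zig-zag graphs}. For Fock's weights \cite{Foc,BCT} attached to an M-curve $\Sigma$, their main theorem reads
\begin{equation}\label{eq:BBG}
\K^{-1}_{\bl,\wh}=\frac1{(2\pi\ii)^2}\iint_{C(I_\bl)\prec C(I_\wh)}\varphi_\bl(\zeta)S(\zeta,\eta)\psi_\wh(\eta)
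+\one_{\{r_\wh\in I_\bl\}}\A^{r_\wh}_{\bl,\wh}-\one_{\{\ell_\wh\in I_\bl\}}\A^{\ell_\wh}_{\bl,\wh}.
\end{equation}
Here $S$ is the Szeg\H{o} kernel of a line bundle $L$ on $\Sigma$, and the last two terms are single integrals; the notation is recalled in Section~\ref{sec:prelim}. The formula extends those of Berggren--Borodin \cite{BB} and Boutillier--de Tili\`ere \cite{BdT} for the Aztec diamond. The recent preprint \cite{Tau} identifies the Kasteleyn matrix of an AZ graph with a map between cohomology groups and inverts it by lifting classes.

Many observables require weights that differ from Fock's by a connection. Scalar connections give the generating function of the heights at several faces. Connections of higher rank count double-dimer loops and webs; see Kenyon \cite{Ken14}, Dub\'edat \cite{Dub}, Basok--Chelkak \cite{BC} and Douglas--Kenyon--Shi \cite{DKS}. Even one monodromy changes the Kasteleyn matrix along a whole path to the boundary. We extend \eqref{eq:BBG} to all connections and then study the scaling limit.

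\subsection{Formula for the twisted inverse Kasteleyn matrix}

A \emph{connection} assigns a matrix $\rho_{\wh\bl}\in\mathrm{GL}_d(\CC)$ to each edge of $\G_\beta$. Put $(\K_\rho)_{\wh,\bl}:=\K_{\wh,\bl}\,\rho_{\wh\bl}$, and let $\rho_\f$ be the monodromy around the bounded face $\f$. In Section~\ref{sec:exact} we define a twisted homology space $\cE$ with
\begin{equation}\label{eq:rank}
\dim\cE=d+\sum_\f\rank(\rho_\f-1),
\end{equation}
and a vector bundle $V$ obtained from $L\otimes\cE$ by explicit modifications at the angles.

\begin{theorem}[cf.\ Theorem~\ref{thm:exact}]\label{thm:A}
For every AZ graph, every Fock weighting and every connection, $\K_\rho$ is invertible if and only if $V$ has a Szeg\H{o} kernel $S_V$. In that case
\begin{equation}\label{eq:main}
\begin{split}
(\K_\rho^{-1})_{\bl,\wh}={}&\frac1{(2\pi\ii)^2}\sum_{\alpha,\alpha'}\oint_\alpha\oint_{\alpha'}\varphi_\bl(\zeta)\,\bigl\langle\pi_\alpha-\pi_0,\;S_V(\zeta,\eta)[\kappa_{\alpha'}-\kappa_0]\bigr\rangle\,\psi_\wh(\eta)\\
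&-\frac1{2\pi\ii}\sum_\alpha\langle\pi_\alpha,\kappa_0\rangle\oint_\alpha\varphi_\bl\psi_\wh .
\end{split}
\end{equation}
The sums run over the angles. The $\kappa$'s are paths from $\wh$ to the boundary, the $\pi$'s are dual paths from the boundary to $\bl$, and $\langle\cdot,\cdot\rangle$ is the intersection pairing twisted by $\rho$.
\end{theorem}

For the trivial scalar connection, $V=L$ and we recover the double integral in \eqref{eq:BBG}. If positive weights differ from Fock's at $m$ faces, then $V$ has rank $m+1$, whatever the size of the graph. In general $S_V$ is not given in closed form: it solves a Riemann--Hilbert problem of size \eqref{eq:rank}. The proof encodes functions on the graph by flows, as in the theory of T-graphs of Kenyon--Sheffield \cite{KS}. Describing boundary conditions by sheaves goes back to Okounkov \cite{Oko}.

\subsection{Scaling limit}

Now let the angle function be periodic, and let $\G_{\beta^n}$ be AZ graphs approximating $n\dom$ for an astroidal domain $\dom$. Let $\Omega:\liq\to\Sigma_+^\circ$ be the diffeomorphism of \cite{BBG} from the rough region onto half of $\Sigma$. Fix distinct $p_1,\dots,p_m\in\liq$, put $\xi_j=\Omega(p_j)$, and take faces $\f_j^n$ with $\f^n_j/n\to p_j$.

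In Section~\ref{sec:cuts} we construct disjoint cuts $\gamma_j$ from $\partial\dom$ to $p_j$. The image of $\gamma_j\cap\liq$ under $\Omega$ and its mirror image join to form an arc $\Gamma_j$ from $\sigma(\xi_j)$ to $\xi_j$. Given $d\times d$ matrices with $X_j^2=0$, let $\rho=1+X_j$ on the edges crossed by a dual path along $n\gamma_j$, and $\rho=1$ elsewhere. Up to gauge, this is the general connection that is flat off the faces $\f_j^n$ and satisfies $(\rho_\f-1)^2=0$.

Let $X=\bigoplus_jX_j$, and let $\cS$ be the operator on $\bigoplus_jL^2(\Gamma_j;\CC^d)$ with kernel
\[
\cS(\xi,\xi')=\frac{\one_{\{i\ne j\}}}{2\pi\ii}\,X_i\,S(\xi,\xi'),\qquad \xi\in\Gamma_i,\ \xi'\in\Gamma_j .
\]
The kernel $S$ depends on $n$ only through a point $t_{\beta^n}\in\RR^g/\ZZ^g$. Write $c(p)$ for the critical value of the real action $\Lambda_p$ of Section~\ref{sec:domains}.

\begin{theorem}\label{thm:B}
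The following hold as $n\to\infty$, uniformly for bounded $X$.
\begin{enumerate}
\item $\det\K_\rho/(\det\K)^d=\det(1+\cS)+o(1)$.
\item Suppose $\det(1+\cS)$ stays away from $0$. Let $\bl/n$ and $\wh/n$ tend to distinct points of $\liq$ off the cuts. Then
\[
(\K_\rho^{-1})_{\bl,\wh}=\frac1{(2\pi\ii)^2}\iint_{C_\bl\times C_\wh}\varphi_\bl(\zeta)S_\rho(\zeta,\eta)\psi_\wh(\eta)+o\bigl(n^{-1}e^{n(c(\wh/n)-c(\bl/n))}\bigr),
\]
where $C_\x$ consists of short steepest descent arcs through $\Omega(\x/n)$ and its mirror image, oriented as in Section~\ref{sec:cuts}, and
\[
S_\rho(\zeta,\eta):=S(\zeta,\eta)-\frac1{2\pi\ii}\sum_j\int_{\Gamma_j}S(\zeta,\xi)\bigl[(1+\cS)^{-1}XS(\cdot,\eta)\bigr](\xi).
\]
\end{enumerate}
\end{theorem}

For $d=2$, the ratio in (1) is Kenyon's double-dimer correlator. The idea of using unipotent monodromies to obtain a finite limit is taken from Dub\'edat \cite{Dub}, who treated the half-plane. For the biased Aztec diamond, Li \cite{Li} has recently proved that the loops themselves converge.

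\subsection{Global fluctuations}

Let $\mathfrak g$ be the Gaussian free field on $\Sigma_+^\circ$ whose covariance is the Dirichlet Green function $\mathcal G(\xi,\xi')\sim-\frac1{2\pi}\log|\xi-\xi'|$. Let $H=(H_1,\dots,H_g)$ be the harmonic measures of the ovals $A_1,\dots,A_g$, and let $\ii T$ be the period matrix. For $y\in\RR^g$, take $Z\in\ZZ^g$ independent of $\mathfrak g$ with
\[
\mathbb P(Z=k)\propto e^{-\pi(k-y)\cdot T^{-1}(k-y)},\qquad\text{and put}\qquad \mathfrak F_y:=\pi^{-1/2}\mathfrak g+(Z-\EE Z)\cdot H .
\]
The law of $\mathfrak F_y$ depends only on $y$ modulo $\ZZ^g$. Let $\bar h=h-\EE h$ be the centered height function on $\G_{\beta^n}$. Our convention is that a dimer crossed with its white vertex on the left contributes $+1$.

\begin{theorem}\label{thm:C}
\begin{enumerate}
\item $\EE\prod_j\bar h(\f_j^n)=\EE\prod_j\mathfrak F_{t_{\beta^n}}(\xi_j)+o(1)$, with moments of $\mathfrak g$ at distinct points given by Wick's rule.
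\item Let $\nu$ be the number of faces in a fundamental domain. Along any subsequence on which $t_{\beta^n}\to y$, and for every $\chi\in C_c(\liq)$,
\[
\frac1{\nu n^2}\sum_\f\chi(\f/n)\bar h(\f)\longrightarrow\int_\liq\chi(p)\,\mathfrak F_y(\Omega(p))\,dp
\]
in moments and in distribution.
\end{enumerate}
\end{theorem}

This confirms the prediction of Kenyon--Okounkov \cite{KO} for AZ graphs, and the role expected for the Abel image of the boundary divisor in \cite[Remark~7.13]{BBG}. The closest earlier result is due to Berggren--Nicoletti \cite{BN}, who found this limit for doubly periodic Aztec diamonds. Like them, we identify the moments by theta function identities. For uniform lozenge tilings of polygons, see Petrov \cite{Pet} and Huang \cite{Hua}. Our argument needs no asymptotics at the arctic curve, because we sum exactly across it.

\subsection{Further directions}

Theorem~\ref{thm:A} has no restriction on the connection or the angles, while Theorem~\ref{thm:B} assumes $(\rho_\f-1)^2=0$ and periodic angles. For general monodromies we expect powers of $n$ in the determinant, but we do not prove this. We also do not treat test functions whose support meets the arctic curve.

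\subsection*{Organization of the paper}

Section~\ref{sec:prelim} states the results we use from \cite{BBG}. Theorem~\ref{thm:A} is proved in Section~\ref{sec:exact}. Section~\ref{sec:cuts} constructs the cuts and their contours, and Section~\ref{sec:asymp} proves Theorems~\ref{thm:B} and~\ref{thm:C}. The last two sections start from \eqref{eq:BBG} and can be read independently of Section~\ref{sec:exact}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Fock's dimer model}

We follow the conventions of \cite{BBG}. The M-curve $\Sigma$ has involution $\sigma$, ovals $A_0,\dots,A_g$, normalized differentials $\omega=(\omega_k)$, theta function $\theta$ and prime form $E$. Its half $\Sigma_+$ is a planar domain, with $A_0$ positively oriented as part of its boundary. Strands are identified with their angles in $A_0$, and $\dab$ is the discrete Abel map.

Orient each edge $\wh\bl$ from white to black, with the face $\f_+$ on its left and $\f_-$ on its right. Let $\alpha_\pm$ be the strand separating $\bl$ from $\f_\pm$. Then $\dab(\bl)=\dab(\f_\pm)+\alpha_\pm$ and $\dab(\wh)=\dab(\bl)-\alpha_+-\alpha_-$. For $t\in\RR^g/\ZZ^g$, Fock's weights are
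\[
\K_{\wh,\bl}=\frac{E(\alpha_+,\alpha_-)}{\theta(t+\dab(\f_+))\,\theta(t+\dab(\f_-))}.
\]
The strands around a vertex have distinct angles.

Let $D_\beta$ be the boundary divisor of $\G_\beta$, which has degree $0$. Put $t_\beta=D_\beta-t\in\RR^g/\ZZ^g$. For a vertex or face $\x$, put $D_\x=\dab(\x)+D_\beta$ and write $D_\x(\alpha)$ for the coefficient of the point $\alpha$. Let $\ang$ be a finite set of angles supporting all divisors that occur. A \emph{gap} is a component of $A_0\setminus\ang$. With $\Pi_\x=\prod_\alpha E(\alpha,\cdot)^{D_\x(\alpha)}$, define
\begin{align*}
\psi_\wh(\eta)&=\theta(t+\dab(\wh)+\eta)\,\Pi_\wh(\eta),&
S(\zeta,\eta)&=\frac{\theta(t_\beta+\eta-\zeta)}{\theta(t_\beta)E(\zeta,\eta)},\\
\varphi_\bl(\zeta)&=\frac{\theta(t+\dab(\bl)-\zeta)}{\Pi_\bl(\zeta)},&
S_\f(\zeta,\eta)&=\frac{\theta(t+\dab(\f)+\eta-\zeta)}{\theta(t+\dab(\f))E(\zeta,\eta)}\frac{\Pi_\f(\eta)}{\Pi_\f(\zeta)} .
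\end{align*}
Call a meromorphic section \emph{global} if it is defined on $\Sigma$ and holomorphic off $\ang$. The $\psi_\wh$ are global sections of one line bundle $L$ of degree $g-1$, and the $\varphi_\bl$ are global sections of its Serre dual. Since $\theta>0$ on $\RR^g$, we have $\ord_\alpha\psi_\wh=D_\wh(\alpha)$ and $\ord_\alpha\varphi_\bl=-D_\bl(\alpha)$, and $L(-D_\f)$ has no cohomology. This gives (F1) and (F2) below. Item (F3) is a form of Fay's identity \cite[Lemma~2.10, Proposition~7.10]{BBG}.
\begin{itemize}
\item[(F1)] Given a face $\f$ and meromorphic germs $y_\alpha$ of $L$ at the angles, there is a unique global $y$ with $\ord_\alpha(y-y_\alpha)\ge D_\f(\alpha)$ for all $\alpha$.
\item[(F2)] A global section of $L$ with orders at least $D_\wh$ is a constant multiple of $\psi_\wh$.
\item[(F3)] For an edge $\wh\bl$, the form $\K_{\wh,\bl}\varphi_\bl\psi_\wh$ has poles only at $\alpha_\pm$, with residues $\mp1$. Moreover,
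\begin{equation}\label{eq:tel}
\K_{\wh,\bl}\,\varphi_\bl(\zeta)\psi_\wh(\eta)=S_{\f_+}(\zeta,\eta)-S_{\f_-}(\zeta,\eta).
\end{equation}
\end{itemize}

\subsection{AZ graphs}\label{sec:AZ}

The graph $\G_\beta$ is bounded by one strand $\beta_e$ for each side $e$ of the Newton polygon $N$. It is connected, its bounded faces are faces of $\G$, and its inner vertices keep all their edges. The edges at an outer vertex are consecutive in $\G$. The outer vertices form four boundary arcs of alternating colors.

Each vertex $\x$ is assigned an inner chamber of the arrangement $(\beta_e)$: its own chamber, or an adjacent one if $\x$ is outer. We call $e$ and its angles \emph{black for $\x$} if that chamber is to the left of $\beta_e$, and \emph{white for $\x$} otherwise. The poles of $\varphi_\bl$ are white for $\bl$, and those of $\psi_\wh$ are black for $\wh$.

The colors divide $\partial N$ into four intervals. Across $\beta_e$, the side $e$ passes from one interval to a neighboring one, and this labels the intervals consistently in all inner chambers \cite[Section~3.6]{BBG}. Fix a black label and the white label following it. Let $I_\wh=[\ell_\wh,r_\wh]$ be the black interval of $\wh$, and $I_\bl$ the white interval of $\bl$, with these labels. Then \eqref{eq:BBG} is \cite[Theorem~4.3]{BBG}. There $C(I)$ consists of small circles around the angles of $I$, and the $\zeta$-circles are the smaller ones.

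For a path $a$ in $\Sigma_+$, put $\hat a=a-\sigma(a)$. The whole-plane inverses $\A^\xi$, for $\xi\in\Sigma_+\setminus\ang$, satisfy
\begin{equation}\label{eq:Adiff}
\A^{\xi}_{\bl,\wh}-\A^{\xi'}_{\bl,\wh}=\frac1{2\pi\ii}\int_{\hat a}\varphi_\bl\psi_\wh\qquad\text{if $a$ runs from $\xi'$ to $\xi$.}
\end{equation}
In \eqref{eq:BBG}, a vertex of $N$ stands for the corresponding gap. By \cite[Definition~2.14, Lemma~4.8]{BBG}:
\begin{itemize}
\item[(F4)] $\A^\xi_{\bl,\wh}=0$ on the two gaps adjacent to $\alpha$ if $\varphi_\bl\psi_\wh$ vanishes at $\alpha$, or if $\alpha$ is black for $\bl$ and white for $\wh$.
\end{itemize}

\subsection{Astroidal domains}\label{sec:domains}

For periodic angles, we let $\ang$ be the set of all angles. The side of $\dom$ parallel to $e$ lies on a line $\{s_e=0\}$, where $s_e$ is affine and positive to the left of the line. We normalize $s_e$ so that each strand $\alpha$ of the torus graph contributes $-ns_{e(\alpha)}(\x/n)+O(1)$ to $D_\x$. Summing over these strands, put
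\[
\Lambda_p(\xi)=-\sum_\alpha s_{e(\alpha)}(p)\log|E(\alpha,\xi)| .
\]
This is minus the real part of the action function of \cite{BBG}. It is $\sigma$-invariant, harmonic off $\ang$, and affine in $p$. Uniformly on compact subsets of $\Sigma\setminus\ang$,
\begin{equation}\label{eq:size}
|\varphi_\bl|\le Ce^{-n\Lambda_{\bl/n}},\qquad|\psi_\wh|\le Ce^{n\Lambda_{\wh/n}},\qquad
|S_\f(\zeta,\eta)|\le\frac{Ce^{n(\Lambda_{\f/n}(\eta)-\Lambda_{\f/n}(\zeta))}}{\operatorname{dist}(\zeta,\eta)} .
\end{equation}
We use the following facts from \cite[Lemmas~5.3 and 6.10, Propositions~6.11, 6.12 and 6.17]{BBG}.
\begin{itemize}
\item[(G1)] The cyclic sequence $(s_e(p))$ has four sign changes if $p\in\dom^\circ$, and two otherwise.
\item[(G2)] $\Lambda_p$ has a critical point in $\Sigma_+^\circ$ exactly when $p\in\liq$. It is unique and nondegenerate, and equals $\Omega(p)$. We put $c(p)=\Lambda_p(\Omega(p))$. The map $\Omega^{-1}$ extends continuously to $\Sigma_+$. For $u$ in a gap, $\Omega^{-1}(u)$ is the only $p$ for which $u$ is a degenerate critical point of $\Lambda_p$, and it lies in $\dom^\circ$.
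\item[(G3)] For $p\ne q$, the function $\Lambda_q-\Lambda_p$ has no critical point in $\Sigma_+^\circ$. By the same count of zeros, it has none on an arc of $A_0$ between consecutive singularities of opposite signs.
\end{itemize}

\section{Exact inverse Kasteleyn formula with a connection}\label{sec:exact}

\subsection{Flows and the bundle $V$}

Attach to each outer black vertex a \emph{leg}, that is, an edge arriving from infinity through the exterior. The faces of the resulting graph are the bounded faces, the regions between consecutive legs of one black arc, and two \emph{white regions} along the white arcs. Each face other than the white regions corresponds to a single face $\f$ of $\G$ and carries the divisor $D_\f$.

For an edge $\e$, put $D_\e=\min(D_{\f_+},D_{\f_-})$. For a leg at $\bl$, the faces $\f_\pm$ are the faces of $\G$ at $\bl$ just beyond its first and last edges. For an ordinary edge, $D_{\wh\bl}=D_\wh$.

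A \emph{flow} $\phi$ assigns a vector of $\CC^d$ to each edge and leg, with sum zero around each black vertex. Its \emph{divergence} at $\wh$ is $\sum_\bl\rho_{\wh\bl}\phi(\wh\bl)$, and it is \emph{closed} if the divergence vanishes. A \emph{potential} $y$ assigns to each face a parallel section along its boundary, meaning $y_\f(\wh)=\rho_{\wh\bl}y_\f(\bl)$, and is zero on the white regions. It defines a closed flow
\[
\partial y(\e)=y_{\f_+}(\bl)-y_{\f_-}(\bl),\qquad\text{$\bl$ the black end of $\e$.}
\]
Let $\cE$ be the space of closed flows modulo the flows $\partial y$.

Suppose there are $F$ bounded faces and $l$ legs. By connectedness, the divergence is onto and $\partial$ is injective. Euler's formula then shows that the closed flows have dimension $d(F+l-1)$. The potentials have dimension $d(F+l-2)-\sum_\f\rank(\rho_\f-1)$. This proves \eqref{eq:rank}.

We also consider flows and potentials whose coefficients are meromorphic sections of $L$. Such a flow is \emph{regular at $\alpha$} if $\ord_\alpha\phi(\e)\ge D_\e(\alpha)$ for all $\e$. It is \emph{regular} if this holds at every angle.

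\begin{definition}
Let $V$ be the sheaf of meromorphic sections of $L\otimes\cE$ that are holomorphic off $\ang$ and whose germ at each $\alpha\in\ang$ is the class of a closed flow regular at $\alpha$.
\end{definition}

Equivalently, the $k$th Laurent coefficient at $\alpha$ must be the class of a closed flow supported on $\{\e:D_\e(\alpha)\le k\}$. These subspaces increase from $0$ to $\cE$, so $V$ is a vector bundle of rank $\dim\cE$.

The \emph{Szeg\H{o} kernel} $S_V(\zeta,\eta)$ is a section of $V$ in $\zeta$ and of its Serre dual in $\eta$, whose only singularity is $\mathrm{Id}/(\eta-\zeta)$ on the diagonal. It exists exactly when $H^0(V)=H^1(V)=0$, and is then unique. In that case, given germs $y_\alpha$, the only global section $s$ of $L\otimes\cE$ with $s-y_\alpha\in V_\alpha$ for all $\alpha$ is
\begin{equation}\label{eq:ML}
s(\zeta)=-\sum_\alpha\res_{\eta=\alpha}S_V(\zeta,\eta)y_\alpha(\eta).
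\end{equation}

For a $\CC^d$-valued function $v$ on the black vertices, put $\phi_v(\wh\bl)=\K_{\wh,\bl}\psi_\wh v(\bl)$. Define $\phi_v$ on each leg so that the sum around its vertex is zero.

\begin{lemma}\label{lem:flows}
The global regular flows are exactly the $\phi_v$. The divergence of $\phi_v$ at $\wh$ is $\psi_\wh\,(\K_\rho v)(\wh)$.
\end{lemma}

\begin{proof}
Sum \eqref{eq:tel} over the edges at $\bl$. If $\bl$ is inner, the sum is zero. If $\bl$ is outer, it is the difference of the kernels $S_\f$ of the two faces beside the leg, so its orders in $\eta$ are at least those required on the leg. Hence $\phi_v$ is a regular flow. Its divergence is as stated by definition.

Conversely, by (F2) a global regular flow has $\phi(\wh\bl)=\K_{\wh,\bl}\psi_\wh x_{\wh\bl}$ with constant vectors $x_{\wh\bl}$. Take two consecutive edges at $\bl$ that are not separated by a leg. Multiply the zero-sum condition at $\bl$ by $\varphi_\bl$, and take the residue at the angle of the strand joining these edges. Only these two edges contribute, and (F3) shows that their vectors $x$ agree. So $x_{\wh\bl}$ depends only on $\bl$.
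\end{proof}

\subsection{Monotone paths}

\begin{lemma}\label{lem:paths}
Let $\alpha\in\ang$.
\begin{enumerate}
\item Each white vertex $\wh$ is joined to infinity by a path whose edges and final leg satisfy $D_\e(\alpha)\le D_\wh(\alpha)$.
\item Each face $\f$ other than the white regions is joined to a white region by a dual path crossing only edges and legs with $D_\e(\alpha)\ge D_\f(\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the trivial scalar connection, for which $\K$ is invertible.

(1) Let $v=\K^{-1}\delta_\wh$ and $k=D_\wh(\alpha)$. The $k$th Laurent coefficient of $\phi_v$ at $\alpha$ is a scalar flow supported on $\{D_\e(\alpha)\le k\}$. Its divergence is nonzero at $\wh$ and zero elsewhere. The component of its support containing $\wh$ must therefore contain a leg.

(2) Let $k=D_\f(\alpha)$, and suppose the set $\mathcal C$ of faces reachable from $\f$ contains no white region. Each $\f'\in\mathcal C$ has $D_{\f'}(\alpha)\ge k$. Define $y_{\f'}$ by (F1), using one fixed germ of order $k-1$ at $\alpha$ and zero germs at the other angles. Put $y=0$ off $\mathcal C$.

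The flow $\partial y$ is regular. Indeed, the fixed germ cancels on edges with both sides in $\mathcal C$, and edges with only one side in $\mathcal C$ have $D_\e(\alpha)\le k-1$. By Lemma~\ref{lem:flows}, $\partial y=\phi_v$ with $\K v=0$. Thus $y=0$, which contradicts $\ord_\alpha y_\f=k-1$.
\end{proof}

\subsection{Formula for $\K_\rho^{-1}$}

Parallel transport along a path from $\wh$ to infinity defines a matrix-valued flow with divergence $\delta_\wh\,\mathrm{Id}$. Let $\kappa_0$ be this flow for an arbitrary path, and $\kappa_\alpha$ the flow for a path as in Lemma~\ref{lem:paths}(1). Their difference has a class $[\kappa_\alpha-\kappa_0]\in\operatorname{Hom}(\CC^d,\cE)$.

Given $\bl$, fix an edge $\wh_0\bl$, with faces $\f_\pm$ and angles $\alpha_\pm$. Let $\pi_0$ be any dual path from a white region to $\f_+$. The pairing $\langle\pi_0,\phi\rangle\in\CC^d$ is the sum of $\pm\phi(\e)$ over the crossed edges, with sign $+$ for crossings from right to left. Each term is transported to $\bl$ along the boundaries of the faces visited after it. The way round each face is part of the data of the path. The sum telescopes on potentials, giving $\langle\pi_0,\partial y\rangle=y_{\f_+}(\bl)$. Hence the difference of two such paths defines a linear map $\cE\to\CC^d$.

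For $\alpha\ne\alpha_+$, let $\pi_\alpha$ be a path to $\f_+$ as in Lemma~\ref{lem:paths}(2). Let $\pi_{\alpha_+}$ be such a path to $\f_-$, followed by the step across $\wh_0\bl$. The path to a white region is taken to be empty.

\begin{theorem}\label{thm:exact}
$\K_\rho$ is invertible if and only if $H^0(V)=H^1(V)=0$. In that case \eqref{eq:main} holds for all choices above, where $\zeta$ circles $\alpha$, $\eta$ circles $\alpha'$, and the $\eta$-circles are the smaller ones.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:exact}}

We first recover a function from its flow. Apart from the last step of $\pi_{\alpha_+}$, every edge crossed by $\pi_\alpha$ has $D_\e(\alpha)\ge D_\bl(\alpha)$. For such an edge, $\varphi_\bl\phi_v(\e)$ is holomorphic at $\alpha$. By (F3), the exceptional step has residue $-v(\bl)$. Therefore
\begin{equation}\label{eq:recover}
v(\bl)=-\sum_\alpha\res_\alpha\varphi_\bl\langle\pi_\alpha,\phi_v\rangle .
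\end{equation}
Also, $\sum_\alpha\res_\alpha\varphi_\bl\langle\pi_0,\phi\rangle=0$ for every global flow $\phi$, by the residue theorem.

Suppose $H^0(V)=0$ and $\K_\rho v=0$. Then $\phi_v$ is closed and regular, so its class vanishes. Replacing $\pi_\alpha$ by $\pi_\alpha-\pi_0$ in \eqref{eq:recover} gives $v=0$. So $\K_\rho$ is invertible.

Conversely, suppose $\K_\rho$ is invertible. Represent $s\in H^0(V)$ by a global closed flow $\phi$. At each $\alpha$ there is a germ of a potential $y_\alpha$ such that $\phi-\partial y_\alpha$ is regular at $\alpha$. Applying (F1) in each face gives a global potential $y$ such that $\phi-\partial y$ is regular. By Lemma~\ref{lem:flows}, $\phi-\partial y=\phi_v$ with $\K_\rho v=0$. Hence $s=0$.

To prove $H^1(V)=0$, we take germs of closed flows $\phi_\alpha$ and find a global closed flow that differs from each $\phi_\alpha$ by a flow regular at $\alpha$. Around a black vertex the values of $\phi_\alpha$ sum to zero, so they are the consecutive differences of germs placed in the corners at that vertex. Apply (F1) in each corner, with its face of $\G$, and take differences again. This gives a global flow $\phi$ with $\phi-\phi_\alpha$ regular at $\alpha$ for all $\alpha$. Its divergence at $\wh$ has orders at least $D_\wh$, so it equals $\psi_\wh x(\wh)$ by (F2). The flow $\phi-\phi_v$ with $v=\K_\rho^{-1}x$ is the one required.

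Finally, let $v=\K_\rho^{-1}\delta_\wh$, regarded as matrix-valued. The flow $\phi_v-\psi_\wh\kappa_0$ is closed; let $s$ be its class. The flow $\phi_v-\psi_\wh\kappa_{\alpha}$ is closed and regular at $\alpha$, so $s-\psi_\wh[\kappa_\alpha-\kappa_0]\in V_\alpha$. Thus $s$ is given by \eqref{eq:ML} with $y_\alpha=\psi_\wh[\kappa_\alpha-\kappa_0]$. By \eqref{eq:recover},
\[
v(\bl)=-\sum_\alpha\res_\alpha\varphi_\bl\langle\pi_\alpha-\pi_0,s\rangle-\sum_\alpha\langle\pi_\alpha,\kappa_0\rangle\res_\alpha\varphi_\bl\psi_\wh .
\]
Substituting $s$ gives \eqref{eq:main}. \qed

\subsection{Example: the trivial connection}

For $d=1$ and $\rho=1$, the flux from one black arc to the other identifies $\cE$ with $\CC$. The four labels of Section~\ref{sec:AZ} correspond to the four boundary arcs, and next to the side $\beta_e$ the interval labeled by its arc is $e$ alone.

Along a path on which $D(\alpha)$ is nonzero and has constant sign, $\alpha$ keeps its color and its label. Such a path cannot reach the arc with that label, since $D(\alpha)$ would vanish there. So no dual path with $D(\alpha)>0$ joins the white regions, and no path with $D(\alpha)<0$ joins the black arcs. By planar duality, $V=L$ and $S_V=S$.

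For the same reason, when $\alpha$ is a pole of $\varphi_\bl$ or $\psi_\wh$, its interval determines the boundary arc used by $\pi_\alpha$ or $\kappa_\alpha$. For suitable $\pi_0,\kappa_0$, the double integral in \eqref{eq:main} is therefore taken over $C(I_\bl)\times C(I_\wh)$. This is the double integral of \eqref{eq:BBG} with the opposite nesting, as in \cite[Theorem~1.3]{BBG}.

\section{Contours and cuts}\label{sec:cuts}

From now on the angle function is periodic.

\subsection{Deforming the contours}

A \emph{contour} is a simple piecewise smooth path $a$ in $\Sigma_+^\circ$ with endpoints in gaps. Its double $\hat a$ bounds a domain $\Delta(a)$ on its left. We call $a$ \emph{adapted to $\bl$} if:
\begin{itemize}
\item $\Delta(a)$ contains the angles of $I_\bl$ and none from the other white interval of $\bl$;
\item each endpoint lies in a gap adjacent to an angle that is black for $\bl$.
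\end{itemize}
Exchanging the colors defines contours $a'$ \emph{adapted to $\wh$}. The pair is in \emph{general position} if $a$ and $a'$ cross transversally and have distinct endpoints, and no endpoint of $a$ lies between an endpoint of $a'$ and its white angle. At a crossing $\xi$, put $\epsilon(\xi)=1$ if $a'$ leaves $\Delta(a)$, and $\epsilon(\xi)=-1$ otherwise.

\begin{lemma}\label{lem:contour}
For adapted contours in general position,
\[
\K^{-1}_{\bl,\wh}=\frac1{(2\pi\ii)^2}\iint_{\hat a\times\hat a'}\varphi_\bl(\zeta)S(\zeta,\eta)\psi_\wh(\eta)+\sum_{\xi\in a\cap a'}\epsilon(\xi)\A^\xi_{\bl,\wh}.
\]
\end{lemma}

\begin{proof}
Put $P(\eta)=\frac1{2\pi\ii}\oint_{C(I_\bl)}\varphi_\bl S(\cdot,\eta)$, with $\eta$ outside the circles. The same integral over $\hat a$ equals $P-\one_{\Delta(a)}\varphi_\bl$, which is therefore holomorphic at all angles. Write $\Delta(a')\cap A_0=(\ell,r)$. By the residue theorem and \eqref{eq:Adiff}, the right-hand side of the lemma equals
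\[
\sum_{\alpha\in(\ell,r)}\res_\alpha(P\psi_\wh)+\one_{\{r\in\Delta(a)\}}\A^r_{\bl,\wh}-\one_{\{\ell\in\Delta(a)\}}\A^\ell_{\bl,\wh}.
\]
Move $r$ up to its white angle, and then through its white interval until it immediately precedes the first angle $\alpha_1$ of that interval. The expression does not change when $r$ passes an angle, because $\psi_\wh$ has no pole there and the first two terms compensate. When $r$ passes an endpoint of $a$, it is adjacent to an angle that is black for $\bl$ and white for $\wh$. Then $\A^r_{\bl,\wh}=0$ by (F4), and again nothing changes.

In the final position, the second term equals $\one_{\{r_\wh\in I_\bl\}}\A^{r_\wh}_{\bl,\wh}$. Indeed, the indicators agree if $\alpha_1$ is white for $\bl$, and otherwise both terms vanish by (F4). Treating $\ell$ in the same way gives \eqref{eq:BBG}.
\end{proof}

\begin{lemma}\label{lem:A}
Uniformly for $\xi$ in compact subsets of $\Sigma_+^\circ$,
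\[
|\A^\xi_{\bl,\wh}|\le\frac{C}{1+|\bl-\wh|}\,e^{n(\Lambda_{\wh/n}(\xi)-\Lambda_{\bl/n}(\xi))}.
\]
\end{lemma}

\begin{proof}
This is clear when $|\bl-\wh|$ is bounded. Otherwise write $n(\Lambda_{\wh/n}-\Lambda_{\bl/n})=|\bl-\wh|\,\Lambda$, where $\Lambda$ depends only on the direction of $\wh-\bl$. By (G3) and the minimum principle, there is a path from $\xi$ to an angle where $\Lambda=-\infty$, along which $\Lambda$ first decreases linearly and then stays below $\Lambda(\xi)$. End this path in an adjacent gap. There $\A_{\bl,\wh}$ vanishes by (F4) once $|\bl-\wh|$ is large. Now \eqref{eq:Adiff} and \eqref{eq:size} give the bound. A small perturbation of the path serves for nearby points and directions, so the bound is uniform by compactness.
\end{proof}

\subsection{Saddle points and cuts}

Call an angle \emph{black at $p$} if $s_{e(\alpha)}(p)>0$, and \emph{white at $p$} if $s_{e(\alpha)}(p)<0$. There $\Lambda_p$ equals $+\infty$ and $-\infty$ respectively.

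Near a critical point $z\in\Sigma_+\setminus\ang$, the level set of $\Lambda_p$ divides $\Sigma_+$ into sectors that are alternately \emph{high} and \emph{low}. By the maximum principle on $\Sigma$ and reflection in $\sigma$, each high sector contains the start of a \emph{high ray}. This is a path in $\Sigma_+^\circ$ from $z$ to a black angle, along which $\Lambda_p>\Lambda_p(z)$. \emph{Low rays} are defined similarly and end at white angles. We use two configurations.
\begin{itemize}
\item[(i)] $z=\Omega(p)\in\Sigma_+^\circ$. We let $a$ consist of the two high rays and $a'$ of the two low rays.
\item[(ii)] $z\in A_0$ has three consecutive sectors that are low, high and low. We let $a$ be the high ray, and let $a'$ consist of the two low rays.
\end{itemize}
In both cases $a$ and $a'$ cross exactly once, after pushing $a'$ off $A_0$ in case (ii). Since $\Sigma_+$ is planar, \emph{their endpoints alternate along $A_0$}.

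Write the side of $\dom$ parallel to $e=[v_-,v_+]$, oriented counterclockwise, as $t_e\vec e$. After summation by parts, admissibility of $\dom$ reads $\sum_et_e\det(v_-,\vec e)=0$. The determinants are positive if the origin is inside $N$, so some $t_{e_*}$ is positive. Fix this side. The domain lies to its left, and $e_*$ is black for the vertices near its interior points.

\begin{lemma}\label{lem:segments}
Some gap adjacent to an angle of $e_*$ contains infinitely many points $u$ with the following property. A segment $\tau_u$ joins an interior point of the side $e_*$ to $\Omega^{-1}(u)$. Apart from its initial point, it lies in $\dom^\circ\cap\{s_{e_*}>0\}$. For every $p\in\tau_u$, the point $u$ is a critical point of $\Lambda_p$ of type \textup{(ii)}. These segments are disjoint from each other and from $\liq$.
\end{lemma}

\begin{proof}
Let $p_0$ be a generic point of the side. Leaving the graph near $np_0$ changes only the color of $e_*$, and reduces the number of color changes from four to two \cite[Lemma~3.15]{BBG}. So both neighbors of $e_*$ are white at $p_0$. Consider the arc of $A_0$ between their angles that contains the angles of $e_*$. On this arc $\Lambda_{p_0}$ is smooth and has a maximum $u$. By (G3), different points $p_0$ give different $u$. Hence infinitely many of these maxima lie in one gap.

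The points $p$ for which $u$ is critical form a line, which is transversal to the side by (G3). Follow it from $p_0$ into $\{s_{e_*}>0\}$ for as long as the second derivative $\Lambda_p''(u)$ along $A_0$ is nonpositive. There $u$ is of type (ii). The alternating endpoints, together with $e_*$, give four sign changes, so $p\in\dom^\circ$ by (G1). Since $\dom$ is bounded, we reach a point with $\Lambda_p''(u)=0$. By (G2) it is $\Omega^{-1}(u)$.

For disjointness, suppose one point $p\in\dom^\circ$ has two such critical points $z,\tilde z$, each of type (i) or as above, with $\Lambda_p(z)\ge\Lambda_p(\tilde z)$. The path $a$ of $z$ separates the two white intervals, and the path $a'$ of $\tilde z$ joins them. At a common point we have $\Lambda_p\ge\Lambda_p(z)\ge\Lambda_p(\tilde z)\ge\Lambda_p$. That point is therefore both $z$ and $\tilde z$.
\end{proof}

Choose distinct such points $u_1,\dots,u_m$, and disjoint smooth arcs $\Gamma_j^+$ in $\Sigma_+^\circ$ from $u_j$ to $\xi_j$. Put $\Gamma_j=\hat\Gamma_j^+$. The \emph{cut} $\gamma_j$ is $\tau_{u_j}$ followed by $\Omega^{-1}(\Gamma_j^+)$. The cuts are disjoint simple arcs.

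Approximate $n\gamma_j$ within $o(n)$ by a simple dual path from an outer face to $\f_j^n$ that has white vertices on its left. Such a path exists, because a step in the wrong direction can be replaced by a detour around a vertex.

\subsection{Contours along a cut}

Fix one cut $\gamma$, with arc $\Gamma$. Let $U\subset\Sigma\setminus\ang$ be a closed, smooth, $\sigma$-invariant disc containing $\Gamma$ in its interior. Let $U'\Subset U^\circ$ be a smaller $\sigma$-invariant neighborhood of $\Gamma$. For $p\in\gamma$, let $z(p)\in\Gamma$ be its critical point, $u$ or $\Omega(p)$, and put $c(p)=\Lambda_p(z(p))$. Both are continuous along $\gamma$.

\begin{lemma}\label{lem:subdiv}
There is $\delta>0$ such that, for every $\varepsilon>0$, the cut can be divided into arcs $\gamma^1,\dots,\gamma^M$ with levels $c_k$ and contours $a_k,a_k'$ as follows. On $\gamma^k$ we have $|c-c_k|\le\varepsilon$. For all $p$ in a neighborhood of $\gamma^k$,
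\begin{equation}\label{eq:levels}
\Lambda_p-c_k\ge\begin{cases}-\varepsilon&\text{on }a_k,\\ \delta&\text{on }a_k\setminus U',\end{cases}
\qquad
c_k-\Lambda_p\ge\begin{cases}-\varepsilon&\text{on }a'_k,\\ \delta&\text{on }a'_k\setminus U'.\end{cases}
\end{equation}
For large $n$, the contours $a_k$ and $a_k'$ are adapted to the black and white vertices whose rescaled positions lie in that neighborhood. The first and last pairs are formed by rays for the two endpoints of $\gamma$.
\end{lemma}

\begin{proof}
We first find $\delta$ such that, for every $p\in\gamma$, the rays can be chosen with $|\Lambda_p-c(p)|\ge2\delta$ off $U'$. By compactness it suffices to do this for $p$ near a given $p_0\in\gamma$.

Take a small disc $B\subset U'$ around $z(p_0)$, symmetric if $z(p_0)$ is real, such that $\Lambda_{p_0}-c(p_0)$ has only simple zeros on $\partial B$. From each arc of $\partial B\cap\Sigma_+$ between zeros, fix a path to an angle along which this function keeps its sign. For $p$ near $p_0$ these arcs persist, and $|\Lambda_p-c(p)|\ge2\delta$ on the fixed paths for some $\delta>0$. By the maximum principle in $B$, each sector at $z(p)$ is joined within $B$ to one of these arcs without a change of sign. Continuing along that arc and its fixed path gives the required ray.

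Now fix $\varepsilon$. For each $p\in\gamma$, form $a$ and $a'$ from these rays, pushing $a'$ slightly off $A_0$ in case (ii). With level $c(p)$, they satisfy \eqref{eq:levels} on a neighborhood of $p$. A finite subcover gives the subdivision. Move the endpoints that lie at angles slightly into adjacent gaps, first for all the $a_k$ and then, by much less, for the $a_k'$.

The four endpoints alternate and are adjacent to angles of the required colors. Those angles lie in four different intervals for every nearby vertex, with locally constant labels. So the contours are adapted once they are suitably oriented.
\end{proof}

By the same order of choices and a small perturbation, any finite collection of such contours can be put in general position.

\subsection{Summation along a cut}

Divide the dual path into consecutive pieces following the $\gamma^k$, with end faces $\f^0,\dots,\f^M$. Trivialize $L$ over $U$. For $F$ holomorphic near $U\times U$, put
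\[
\mathcal M_n(F)=\sum_{k=1}^M\ \sum_{\wh\bl\text{ in piece }k}\frac{\K_{\wh,\bl}}{(2\pi\ii)^2}\iint_{(\hat a_k\cap U)\times(\hat a'_k\cap U)}\varphi_\bl(\zeta)\psi_\wh(\eta)F(\zeta,\eta).
\]

\begin{proposition}\label{prop:sum}
If $\varepsilon$ is small enough, then $\mathcal M_n(F)=\frac1{2\pi\ii}\int_\Gamma F(\xi,\xi)+o(1)\sup_{U\times U}|F|$.
\end{proposition}

\begin{proof}
Assume $|F|\le1$. Put $\Theta(\xi)=\frac1{2\pi\ii}\int_{\sigma(\xi)}^\xi F(x,x)$, integrating within $U$, and
\[
J(\f;a,a')=\frac1{(2\pi\ii)^2}\iint_{(\hat a\cap U)\times(\hat a'\cap U)}S_\f F+\sum_{\xi\in a\cap a'\cap U}\epsilon(\xi)\Theta(\xi).
\]
By \eqref{eq:tel},
\[
\mathcal M_n(F)=\sum_k\bigl(J(\f^k;a_k,a_k')-J(\f^{k-1};a_k,a_k')\bigr).
\]

\emph{Junctions.} We claim that $J(\f^k;a_k,a_k')-J(\f^k;a_{k+1},a_{k+1}')$ is exponentially small. Let $p$ be the common endpoint of $\gamma^k$ and $\gamma^{k+1}$, and put $W=\one_{\Delta(a_{k+1})}-\one_{\Delta(a_k)}$. Both contours are adapted to the same vertices, so the support of $W$ contains no angle that is white at $p$. By the minimum principle, $\Lambda_p\ge c(p)-2\varepsilon$ on this support.

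We need a better bound on $\partial U$. Choose a radius such that the discs of that radius centered on $\partial U$ avoid $U'$ and $\ang$, and every $\Lambda_p$ with $p\in\gamma$ oscillates by less than $\delta/2$ on them. These harmonic functions are nonconstant and form a compact family. So there is $\delta_1\in(0,\delta/2)$, independent of $\varepsilon$, such that the value at the center differs by at least $\delta_1$ from both the minimum and the maximum on the disc. A disc centered in the support of $W$ either meets $\hat a_k\cup\hat a_{k+1}$ or lies in that support. In both cases,
\begin{equation}\label{eq:margin}
\Lambda_p\ge c(p)+\delta_1-2\varepsilon\qquad\text{on }\partial U\cap\operatorname{supp}W .
\end{equation}

Take $\varepsilon<\delta_1/10$, and apply the residue theorem in $\zeta$ to the region $U$ weighted by $W$. Replacing $a_k$ by $a_{k+1}$ changes the double integral by two terms. The first is an integral with $\zeta\in\partial U\cap\operatorname{supp}W$. It is exponentially small by \eqref{eq:size}, \eqref{eq:levels} and \eqref{eq:margin}. The second is the residue on the diagonal,
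\[
-\frac1{2\pi\ii}\int_{\hat a'_k\cap U}W(\eta)F(\eta,\eta).
\]
By \eqref{eq:margin}, $W$ vanishes on $\hat a_k'\cap\partial U$. So this term exactly cancels the change in $\sum\epsilon(\xi)\Theta(\xi)$. Replacing $a'_k$ by $a'_{k+1}$ is symmetric, and the claim follows. The same computation shows that $J$ is unchanged by deformations supported in the interior of $U$. We are left with
\[
\mathcal M_n(F)=J(\f^M;a_M,a_M')-J(\f^0;a_1,a_1')+o(1).
\]

\emph{Initial point.} At the initial point $p_0$, the point $u$ is a nondegenerate maximum of $\Lambda_{p_0}$ along $A_0$, by (G2). Deform $a_1'$ within the low sectors so that it runs along $A_0$ near $u$. There it cancels with its mirror image, and the crossing contributes $\Theta(u)=0$. On the rest of $\hat a_1'$, the function $\Lambda_{p_0}$ is bounded above by a constant smaller than $c(p_0)$, while $\Lambda_{p_0}\ge c(p_0)$ on $\hat a_1$. Hence $J(\f^0;a_1,a_1')\to0$.

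\emph{Terminal point.} Deform $a_M$ and $a_M'$ locally into the steepest paths through $\Omega(\f^M/n)$. They cross only there. The sign is $\epsilon=1$, because $I_\bl$ follows $I_\wh$ and so $a_M'$ starts inside $\Delta(a_M)$. For some $b>0$, the double integral is at most
\[
C\iint_{\RR^2}\frac{e^{-bn(x^2+y^2)}}{|x|+|y|}\,dx\,dy=O(n^{-1/2}).
\]
Thus $J(\f^M;a_M,a_M')=\Theta(\Omega(\f^M/n))+o(1)$, which proves the proposition.
\end{proof}

\section{Asymptotics: twisted matrices and global fluctuations}\label{sec:asymp}

\subsection{Proof of Theorem~\ref{thm:B}}

Choose the discs $U_j$ disjoint. Choose conformal coordinates $x_j$ with $|x_j|<1$ on $U_j$, whose closed unit discs are disjoint and lie inside the charts. For $i\ne j$, expand
\[
S(\zeta,\eta)=\sum_{l,l'\ge0}\mathbf s_{il,jl'}\,x_i(\zeta)^lx_j(\eta)^{l'},
\]
and put $\mathbf s_{il,il'}=0$. The coefficients decay geometrically, uniformly in $t_{\beta^n}$. So $\mathbf s$ is an operator on $\ell^2$ with bounded trace norm. Apply Lemma~\ref{lem:subdiv} to all cuts with a common $\delta$, and take $\varepsilon<\delta/20$ small enough for Proposition~\ref{prop:sum}.

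For edges $\e=\wh\bl$ and $\e'=\wh'\bl'$ crossed by the cuts, put
\[
R_{\e,\e'}=e^{n(c_\e-c_{\e'})}\K^{-1}_{\bl,\wh'}\K_{\wh',\bl'},
\]
where $c_\e$ is the level of the piece containing $\e$. Then $\det\K_\rho/(\det\K)^d=\det(1+XR)$. Write $R=R^0+R^1$, where $R^0$ consists of the blocks in which $\e$ and $\e'$ lie on the same cut. Since $XR^0X=0$, we have $1+XR=(1+XR^0)(1+XR^1)$. Hence
\begin{equation}\label{eq:nil}
\det(1+XR)=\det(1+XR^1),\qquad(1+XR)^{-1}X=(1+XR^1)^{-1}X ,
\end{equation}
the second identity holding when the determinant is nonzero.

Let $\e$ and $\e'$ lie on cuts $i\ne j$, and apply Lemma~\ref{lem:contour} with the contours of their pieces. A crossing point lies outside $U_i$ or outside $U_j$. By Lemma~\ref{lem:A} and \eqref{eq:levels}, it contributes $O(e^{-(\delta-\varepsilon)n})$ to $R_{\e,\e'}$. By \eqref{eq:size}, so does the part of the double integral outside $U_i\times U_j$. For $\e=\wh\bl$ in piece $k$ of cut $j$, define
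\[
\Phi_{\e,jl}=\frac{e^{nc_\e}}{2\pi\ii}\int_{\hat a_k\cap U_j}\varphi_\bl\,x_j^l,\qquad
\Psi_{jl,\e}=\frac{e^{-nc_\e}\K_{\wh,\bl}}{2\pi\ii}\int_{\hat a'_k\cap U_j}\psi_\wh\,x_j^l .
\]
The number of edges is polynomial in $n$ and the weights are bounded. So for large $n$,
\[
R^1=\Phi\mathbf s\Psi+\mathcal R,\qquad\|\mathcal R\|\le e^{-\delta n/2},\qquad\|\Phi\|,\|\Psi\|\le e^{2\varepsilon n}.
\]
By Proposition~\ref{prop:sum}, $\Psi\Phi$ converges in Hilbert--Schmidt norm to the block diagonal operator $Q$ with entries $Q_{jl,jl'}=\frac1{2\pi\ii}\int_{\Gamma_j}x_j^{l+l'}dx_j$. Therefore
\[
\det(1+XR^1)=\det(1+X\mathcal R)\,\det\bigl(1+\Psi(1+X\mathcal R)^{-1}X\Phi\,\mathbf s\bigr)=\det(1+XQ\mathbf s)+o(1).
\]
The last determinant is $\det(1+\cS)$, which proves (1).

For (2), take contours of type (i) for $\bl$ and $\wh$ that follow the steepest paths near their saddle points. Let $C_\bl$ and $C_\wh$ be the parts of the doubled contours in small discs around these points, chosen disjoint from each other and from the $U_j$. Decrease $\delta$ beforehand if necessary.

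The localization above then applies to $\K^{-1}_{\bl,\wh}$, and to the entries between $\bl$ or $\wh$ and the cuts, with levels $c(\bl/n)$ and $c(\wh/n)$. The new row of $\Phi$ and the new column of $\Psi$ have norm $O(n^{-1/2})$. By the resolvent identity,
\[
(\K_\rho^{-1})_{\bl,\wh}=\K^{-1}_{\bl,\wh}-\sum_{\e=\wh_1\bl_1,\ \e'=\wh_2\bl_2}\K^{-1}_{\bl,\wh_1}\K_{\wh_1,\bl_1}\,e^{n(c_{\e'}-c_\e)}\bigl[(1+XR)^{-1}X\bigr]_{\e,\e'}\,\K^{-1}_{\bl_2,\wh}.
\]
Use \eqref{eq:nil} to replace $R$ by $R^1$. The hypothesis makes $(1+XQ\mathbf s)^{-1}$ bounded. Hence $\|(1+XR^1)^{-1}\|=O(e^{4\varepsilon n})$, and all localization errors remain exponentially small. Finally,
\[
\Psi(1+XR^1)^{-1}X\Phi=(1+XQ\mathbf s)^{-1}XQ+o(1),
\]
and substituting this gives the kernel $S_\rho$ with the stated error. \qed

\subsection{Moments of the height function}

\begin{proof}[Proof of Theorem~\ref{thm:C}(1)]
Up to a constant, $h(\f_j^n)$ counts the dimers crossed by the $j$th cut. By \cite{Ken97}, $\EE\prod_j\bar h(\f_j^n)$ is a signed sum over permutations without fixed points. A cycle $(j_1\dots j_k)$ contributes the factor $\tr(R_{j_1j_2}\cdots R_{j_kj_1})$, where $R_{ij}$ are the blocks of $R$.

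Take $d=k$, let $X_{j_r}$ be $x$ times the matrix unit $(r,r+1)$ with indices modulo $k$, and let the other $X_j$ vanish. The trace above is $(-1)^{k-1}$ times the coefficient of $x^k$ in $\det(1+XR)$. Thus Theorem~\ref{thm:B}(1) gives
\begin{equation}\label{eq:mom}
\EE\prod_j\bar h(\f^n_j)=\frac1{(2\pi\ii)^m}\int_{\Gamma_1}\!\cdots\!\int_{\Gamma_m}\det\bigl[\one_{\{i\ne j\}}S(\zeta_i,\zeta_j)\bigr]+o(1).
\end{equation}

Write $y=t_{\beta^n}$. Fay's determinant identity \cite[Corollary~2.19]{Fay} states that
\[
\det\Bigl[\frac{S(\zeta_i,\eta_j)}{S(\zeta_i,\eta_i)}\Bigr]=\frac{\theta\bigl(y+\sum_i(\eta_i-\zeta_i)\bigr)\,\theta(y)^{m-1}}{\prod_i\theta(y+\eta_i-\zeta_i)}\prod_{i<j}\frac{E(\zeta_i,\zeta_j)E(\eta_i,\eta_j)}{E(\zeta_i,\eta_j)E(\eta_i,\zeta_j)} .
\]
Put $\eta_i=\zeta_i+s_i$ in local coordinates and work modulo all $s_i^2$. On the left, the coefficient of $s_1\cdots s_m$ is the determinant in \eqref{eq:mom}. On the right, the Abel image of $\eta_i-\zeta_i$ is $s_i\omega(\zeta_i)$. Each cross-ratio equals $1+s_is_jB(\zeta_i,\zeta_j)$, where $B=d_1d_2\log E$.

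To integrate, we use
\[
\frac1{2\pi\ii}\int_{\Gamma_i}\omega=\frac{TH(\xi_i)}{2\pi},\qquad
\frac1{(2\pi\ii)^2}\int_{\Gamma_i}\int_{\Gamma_j}B=\frac{\mathcal G(\xi_i,\xi_j)}\pi+\frac{H(\xi_i)\cdot TH(\xi_j)}{2\pi}.
\]
In each identity, both sides are harmonic in $\xi_i$ and vanish on $A_0$. In the second, both have the singularity $-\frac1{2\pi^2}\log|\xi_i-\xi_j|$. For $\xi_i\in A_k$ the arc $\Gamma_i$ becomes the cycle $B_k$, and the two sides agree because $\oint_{B_k}\omega_l=\ii T_{kl}$ and $\oint_{B_k}B=2\pi\ii\,\omega_k$. The identities follow from the maximum principle.

Hence the integral in \eqref{eq:mom} is the coefficient of $s_1\cdots s_m$ in
\[
\exp\Bigl(\frac1\pi\sum_{i<j}s_is_j\mathcal G(\xi_i,\xi_j)\Bigr)\,\frac{\mathcal Z\bigl(\sum_is_iH(\xi_i)\bigr)}{\prod_i\mathcal Z(s_iH(\xi_i))},\qquad
\mathcal Z(v):=e^{v\cdot Tv/4\pi}\,\frac{\theta(y+Tv/2\pi)}{\theta(y)} .
\]
Poisson summation gives $\theta(y)=(\det T)^{-1/2}\sum_ke^{-\pi(k-y)\cdot T^{-1}(k-y)}$, so $\mathcal Z(v)=\EE e^{v\cdot(Z-y)}$. Modulo the $s_i^2$, dividing by $\prod_i\mathcal Z(s_iH(\xi_i))$ replaces $Z-y$ by $Z-\EE Z$. The coefficient is therefore $\EE\prod_j\mathfrak F_y(\xi_j)$.
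\end{proof}

The faces were only required to satisfy $\f_j^n/n\to p_j$. So the convergence is uniform on compact sets of tuples of distinct points.

\subsection{Convergence of the field}

\begin{lemma}\label{lem:bound}
For $p=\bl/n$ and $q=\wh/n$ in a small neighborhood of a point of $\liq$,
\[
|\K^{-1}_{\bl,\wh}|\le\frac{Ce^{n(c(q)-c(p))}}{1+|\bl-\wh|}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:contour} to contours of type (i) that depend smoothly on $p,q$ and follow the steepest paths near $\Omega(p),\Omega(q)$. They cross once, transversally. At the crossing, $\Lambda_q-\Lambda_p\le c(q)-c(p)$, so Lemma~\ref{lem:A} bounds the single integral.

Measure arclength along each contour from the crossing, and let the saddle points be at $x_0$ and $y_0$. Since $\Omega$ is a diffeomorphism, $|x_0|+|y_0|\ge b|p-q|$ for some $b>0$. After division by $e^{n(c(q)-c(p))}$, and for $b$ small enough, the double integral is at most
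\[
C\iint_{\RR^2}\frac{e^{-bn((x-x_0)^2+(y-y_0)^2)}}{|x|+|y|}\,dx\,dy\le\frac C{\sqrt n+n|p-q|}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:meanzero}
Consider a square of side $l$ whose double, divided by $n$, lies in such a neighborhood. Let $\chi$ be a function on the faces in the square with $|\chi|\le1$ and sum zero. Then each moment of $Y=l^{-2}\sum_\f\chi(\f)\bar h(\f)$ is bounded independently of $n$, $l$ and $\chi$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bound}, the indicators of two edges have covariance $O((1+|\e-\e'|)^{-2})$. Take faces $\f_1,\dots,\f_4$ in the square, and let $r$ be the distance between $\{\f_1,\f_2\}$ and $\{\f_3,\f_4\}$. Join each pair by a dual path following boundedly many segments and circular arcs, so that the two paths stay at distance at least $r/C-C$. Summing over their edges gives
\[
\bigl|\operatorname{Cov}\bigl(h(\f_1)-h(\f_2),\,h(\f_3)-h(\f_4)\bigr)\bigr|\le\frac{Cl}{1+r}.
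\]
The average of the right-hand side over the four faces is bounded. Since $\chi$ has sum zero, this bounds $\operatorname{Var}Y$.

Next, sum by parts along rows and columns. This writes $Y$ as a linear combination of $O(l^2)$ centered edge indicators with coefficients $O(1/l)$. By the determinantal structure and Lemma~\ref{lem:bound}, its $k$th cumulant is at most
\[
C_k\,l^{-k}\sum_{j=1}^k\ \sum_{\e_1,\dots,\e_j}\ \prod_{i\in\ZZ/j\ZZ}\frac1{1+|\e_i-\e_{i+1}|}
\]
in absolute value. The inner sum is $O(l^2)$ for $j=1$, $O(l^2\log(2l))$ for $j=2$, and $O(l^j)$ for $j\ge3$. So every cumulant of order $k\ge3$ is bounded as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
Let $m$ be even. Let $Y_0$ be the average of $\bar h$ over a small macroscopic square in $\liq$. Let $Y_1,\dots,Y_m$ be the averages over macroscopic subsquares at positive distance from each other. By Lemma~\ref{lem:meanzero}, each $Y_i-Y_0$ is bounded in $L^m$. By part (1), $\EE\,Y_1\cdots Y_m$ is bounded. H\"older's inequality now gives $\|Y_0\|_m^m\le C(1+\|Y_0\|_m)^{m-1}$, so $Y_0$ is bounded in $L^m$.

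Cover the support of $\chi$ by a grid of squares of macroscopic side $r$. Apply Lemma~\ref{lem:meanzero} along a chain of nested squares whose sides halve. It shows that each grid square contributes $O(r^2\log(1/r))$, in every $L^m$ norm, to the sum in the theorem.

For any $m$, expand the $m$th moment of that sum over $m$-tuples of grid squares. Tuples in which two squares touch or coincide contribute $O(r^2\log^m(1/r))$ in total. The other tuples converge by part (1). The limiting correlations have only logarithmic singularities, so letting $r\to0$ gives convergence of all moments. The limit has sub-Gaussian tails and is determined by its moments. Convergence in distribution follows.
\end{proof}

\end{document}
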